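# Uniqueness for reflected rough differential equations at Brownian regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Gassiat's conjecture that multidimensional reflected rough differential equations have unique solutions when the driver has finite ψ-variation for a suitable ψ. The sharp condition is $\int_0^1\psi(x)x^{-3}dx=\infty$. It covers almost every semimartingale or Markovian rough path. The theorem applies to smooth domains with oblique reflection, to convex polyhedra and to Harrison–Reiman orthants. In a circular cone, uniqueness can fail even for a driver of finite $p$-variation for every $p>1$. For the Brownian rough path we nevertheless prove almost sure uniqueness in every convex domain, and for every maximal monotone operator whose domain has nonempty interior.

## 1. Introduction

### Setting

Write $a_{s,t}=a_t-a_s$, and let $|K|_{[s,t]}$ denote total variation. A *control* is a continuous superadditive function of intervals that vanishes on the diagonal.

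Let $\mathbf X=(X,\mathbb X)$ be a continuous weakly geometric rough path on $[0,T]$ over $\mathbb R^m$, of finite $p$-variation for some $p\in[2,3)$. Let $f=(f_1,\dots,f_m)$ be $C^3_b$ vector fields on $\mathbb R^d$. Put
$$\|\mathbf X\|_{s,t}=\max(|X_{s,t}|,|\mathbb X_{s,t}|^{1/2}),\qquad f^{(2)}(y)\mathbb X=\sum_{i,j}Df_j(y)f_i(y)\,\mathbb X^{ij}.$$

Let $D\subset\mathbb R^d$ be closed. For $y\in D$, let $\Gamma(y)$ be a closed convex cone of reflection directions, equal to $\{0\}$ in the interior. We study
$$dY=f(Y)\,d\mathbf X+dK,\qquad Y\in D,\qquad dK\in\Gamma(Y)\,d|K|. \tag{1}$$
A drift is included by taking time as a component of $X$.

A *solution* is a continuous pair $(Y,K)$, with $K_0=0$ and $K$ of bounded variation, such that the two constraints hold and
$$r_{s,t}:=Y_{s,t}-K_{s,t}-f(Y_s)X_{s,t}-f^{(2)}(Y_s)\mathbb X_{s,t}\quad\text{satisfies}\quad |r_{s,t}|\le\Omega(s,t)^\theta \tag{2}$$
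for some control $\Omega$ and some $\theta>1$. This is the usual definition by Davie's expansion [5, 6]. It includes the solutions constructed in [1, 2].

### Previous results

Aida [1, 2] proved existence for normal reflection in general domains. Uniqueness was known in two main cases:

* in dimension one, by Deya, Gubinelli, Hofmanová and Tindel [6], extended to càdlàg drivers by Allan, Liu and Prömel [3];
* for drivers of finite $p$-variation with $p<2$ and normal reflection in an orthant, by Falkowski and Słomiński [7].

Gassiat [9] showed that uniqueness fails in a half-plane for every $p>2$. For one particular affine equation he found the sharp modulus of continuity for uniqueness. He conjectured [9, Remark 2.7(1)] that uniqueness holds for general equations at Brownian regularity, for instance under finite ψ-variation for a suitable ψ. He noted that this would admit Markovian rough paths as drivers. Aida [2] also asks for a nontrivial class of reflected rough equations with uniqueness.

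To my knowledge, the question was open even for the Brownian rough path in a half-space. Itô's theory does not answer it, because it compares only adapted solutions.

### New results

A *model* is a nonempty polyhedron $D=\{y:\langle n_i,y\rangle\ge c_i\text{ for all }i\}$ with finitely many constraints, together with directions $d_i$. We write $I(y)$ for the set of constraints active at $y$, and set $\Gamma(y)=\operatorname{cone}\{d_i:i\in I(y)\}$. We require one of the following:

* **(N)** $d_i=n_i$ for all $i$ (normal reflection).
* **(HR)** $D=\mathbb R^d_+$, the $n_i$ are the coordinate vectors, and the $d_i$ are the columns of $R=\mathrm{Id}-Q$, where $(|Q_{ij}|)$ has spectral radius less than $1$ (Harrison–Reiman reflection).

Call $(D,\Gamma)$ *locally polyhedral* if, near each point of $D$, some $C^4$ diffeomorphism carries $D$ to a model and its differential carries $\Gamma$ to the cones of that model.

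A $C^4$ domain with a $C^4$ inward transversal reflection field $\nu$ is locally polyhedral. Indeed, if $\varphi$ parametrises the boundary, the inverse of $(u,h)\mapsto\varphi(u)+h\nu(\varphi(u))$ is such a chart. This includes normal reflection in $C^5$ domains.

A *gauge* is a function $\psi$ on $[0,\infty)$ with $\psi(0)=0$ such that $\psi(x)/x^2$ is positive and nondecreasing for $x>0$. The ψ-variation of $\mathbf X$ is
$$V(s,t)=\sup\sum_{[u,v]}\psi(\|\mathbf X\|_{u,v}),$$
where the supremum is over partitions of $[s,t]$.

**Theorem 1.** *Let $(D,\Gamma)$ be locally polyhedral. Suppose that for some gauge $\psi$,*
$$V(0,T)<\infty\qquad\text{and}\qquad\int_0^1\frac{\psi(x)}{x^3}\,dx=\infty. \tag{O}$$
*Then (1) has at most one solution from each initial point.*

**Corollary 2.**

*(a) Let $\mathbf X$ be the Stratonovich lift of a continuous semimartingale, or a Markovian rough path in the sense of [8, Ch. 16]. Outside one null set, uniqueness holds simultaneously for all locally polyhedral $(D,\Gamma)$, all $f$ and all initial points. In the semimartingale case, any adapted solution of the Stratonovich equation is almost surely this unique solution.*

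*In (b) and (c), let $D$ be the closure of a bounded $C^5$ domain or a convex polytope with nonempty interior, with normal reflection. Let $\beta\in(1/3,1/2)$.*

*(b) Suppose $\mathbf X^n\to\mathbf X$ in the $\beta$-Hölder rough path metric, $y^n\to y$ in $D$, and $\mathbf X$ satisfies (O). Then the solutions provided by [2] for $(y^n,\mathbf X^n)$ converge uniformly to the unique solution for $(y,\mathbf X)$.*

*(c) For a Markovian rough path and a fixed initial point, the support of the law of $(Y,K)$ is the uniform closure of the set of solutions driven by paths in $W^{1,2}$.*

The integral condition is sharp, and the geometric hypothesis cannot be replaced by convexity.

**Theorem 3.**

*(a) For every gauge with $\int_0^1\psi(x)x^{-3}dx<\infty$, uniqueness fails for some driver of finite ψ-variation, with normal reflection in a half-plane.*

*(b) For normal reflection in a circular cone in $\mathbb R^3$, uniqueness fails for some driver that has finite $p$-variation for every $p>1$.*

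Part (a) uses Gassiat's example. Part (b) uses a new one.

Despite (b), the Brownian rough path gives uniqueness in all convex domains. Let $A$ be a maximal monotone operator on $\mathbb R^d$ whose domain has nonempty interior, and let $D$ be the closure of that domain. Consider
$$dY\in f(Y)\,d\mathbf X-A(Y)\,dt. \tag{3}$$
Solutions are defined as for (1), with the constraint on $dK$ replaced by
$$\langle Y_t-x,\,dK_t+x^*dt\rangle\le0\quad\text{as a measure, whenever }x^*\in A(x).$$
Normal reflection in a convex domain is the case where $A$ is the outward normal cone.

**Theorem 4.** *Fix $A$ and $f$, and let $\mathbf X$ be the Stratonovich lift of $(t,B_t)$, where $B$ is a Brownian motion. Almost surely, for all initial times and points, (3) has at most one solution. For each fixed initial condition, the solution of the Stratonovich inclusion is almost surely that solution.*

### Method

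We start from the idea behind Ren and Xu's support theorem [12]. They bound the interaction between noise and reflection by the oscillation of the noise times the total variation of $K$, and they control that variation by Cépa's inequality.

We apply this bound on each cell of an $N$-cell grid. In (2), the interaction term $\int K_{s,u}\,dX_u$ is part of the remainder. Total variation is additive, so the remainders sum to a negative power of $N$. It remains to bound how much the dynamics amplifies this error.

For Theorem 1, the new ingredient is a Lipschitz estimate for the Skorokhod map in a norm that includes discrete iterated integrals, with a constant independent of the grid. For Theorem 4, we follow the flow approach to path-by-path uniqueness of Davie [5] and Shaposhnikov [14].

Throughout, put $\partial\Xi_{s,u,t}=\Xi_{s,t}-\Xi_{s,u}-\Xi_{u,t}$. Chen's relation gives
$$\partial r_{s,u,t}=\big(f(Y)_{s,u}-Df(Y_s)[f(Y_s)X_{s,u}]\big)X_{u,t}+f^{(2)}(Y)_{s,u}\mathbb X_{u,t}. \tag{4}$$

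## 2. A Lipschitz estimate for the Skorokhod map

In this section $(D,\Gamma)$ is a model, and constants depend only on it.

### Projections

For a set $I$ of constraints, put $E_I=\bigcap_{i\in I}n_i^\perp$ and $F_I=\operatorname{span}\{d_i:i\in I\}$. These subspaces are complementary. In case (HR) this holds because the principal submatrices of $R$ are invertible.

Let $\Pi_I$ be the projection onto $E_I$ along $F_I$. Then
$$\Pi_I\Pi_{I'}=\Pi_{I'}\Pi_I=\Pi_I\qquad(I'\subset I). \tag{5}$$
Contraction properties like part (a) below are known [10, 11]. We include a proof.

**Lemma 5.**

*(a) There are a norm $|\cdot|_*$ and $\vartheta<1$ such that $|\Pi_{I_n}\cdots\Pi_{I_1}x|_*\le\vartheta|x|_*$ whenever $I=I_1\cup\dots\cup I_n$ and $x\in F_I$.*

*(b) Let $x=y-k$ and $x'=y'-k'$, with $y,y'\in D$, $k\in\Gamma(y)$ and $k'\in\Gamma(y')$. Then $y-y'$ is a convex combination of the vectors $\Pi_I(x-x')$.*

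*Proof.* (a) In case (N), use the Euclidean norm and induct on $|I|$. The case $I=\emptyset$ is trivial. Let $j$ be the first index with $I_1\cup\dots\cup I_j=I$. Put $I'=\bigcup_{i<j}I_i$ and $y=\Pi_{I_{j-1}}\cdots\Pi_{I_1}x\in F_I$.

By (5) and induction, $\Pi_{I'}y=\Pi_{I'}x$ and $|y-\Pi_{I'}y|\le\vartheta'|x-\Pi_{I'}x|$ for some $\vartheta'<1$. Hence
$$|x|^2-|\Pi_{I_j}y|^2\ge(1-\vartheta'^2)|y-\Pi_{I'}y|^2+|y-\Pi_{I_j}y|^2\ge c|y|^2.$$
The last inequality holds because $y\perp E_I=E_{I'}\cap E_{I_j}$ and there are finitely many index sets. Thus $(1+c)|\Pi_{I_j}y|^2\le|x|^2$. The remaining projections do not increase the norm.

In case (HR), choose a weighted maximum norm $\|\cdot\|$ in which $Q$ has operator norm at most some $\vartheta<1$. Set $|R\xi|_*=\|\xi\|$. If $\Pi_{I'}R\xi=R\xi'$, then $\xi'_i=\xi_i$ outside $I'$ and $\xi'_i=(Q\xi')_i$ on $I'$. So $\|\xi'\|\le\|\xi\|$, and the weighted coordinates of $\xi'$ in $I'$ are at most $\vartheta\|\xi\|$ in absolute value. If $R\xi\in F_I$, then $\xi$ is supported on $I$, and each coordinate in $I$ is updated at least once. This proves (a).

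(b) Every $x\in\mathbb R^d$ has a unique representation $x=\pi(x)-k$ with $\pi(x)\in D$ and $k\in\Gamma(\pi(x))$, and $\pi$ is continuous. In case (N), $\pi$ is the nearest point map. In case (HR), $k=R\xi$, where $\xi$ is the fixed point of the contraction $\xi\mapsto(Q\xi-x)^+$.

The sets
$$\{x:I(\pi(x))=I\}=\{y\in D:I(y)=I\}-\operatorname{cone}\{d_i:i\in I\}$$
are convex and partition $\mathbb R^d$. On the set indexed by $I$, we have $\pi(x)-\pi(x')=\Pi_I(x-x')$. These sets cut any segment into finitely many intervals. Adding the increments of $\pi$ along $[x',x]$ proves (b). ∎

### Discrete norms

Fix a finite grid $t_0<t_1<\cdots$. Its *cells* are the intervals $[t_k,t_{k+1}]$. In the following definitions, intervals and partitions have their endpoints in the grid. For a function $a$ on the grid, put
$$\Lambda(a)_{u,v}=\sum_{u\le t_k<v}a_{u,t_k}\otimes X_{t_k,t_{k+1}}.$$
This vanishes on cells, and $\partial\Lambda(a)_{s,u,t}=a_{s,u}\otimes X_{u,t}$.

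For an interval $J$, let $|a|_J$ be the maximum of $|a|$ over the grid points of $J$. Taking suprema over partitions of $J$, define
$$[a]_J^2=\sup\sum|a_{u,v}|^2,\qquad\{a\}_J=\sup\sum|\Lambda(a)_{u,v}|.$$
If $w$ is also defined between grid points, put
$$o(w)_J^2=\sum_{\text{cells }H\subset J}\operatorname{osc}(w;H)^2,\qquad W_J^2=[w]_J^2+o(w)_J^2.$$
The quantities $[a]_J^2$, $\{a\}_J$ and $W_J^2$ are superadditive in $J$. Also $\operatorname{osc}(w;J)\le3W_J$.

Suppose $J$ is partitioned into intervals $H$, and put $\sigma^2=\sum_H|a|_H^2$. Then
$$[a]_J^2\le\sum_H[a]_H^2+8\sigma^2,\qquad\{a\}_J\le\sum_H\{a\}_H+3\sigma[X]_J. \tag{6}$$
To see this, take any other partition of $J$, and consider those of its intervals $L$ that lie in no single $H$. Each $H$ overlaps at most two of them, so $\sum_L|a|_L^2\le2\sigma^2$. This gives the first inequality. The second follows by Cauchy–Schwarz from
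$$\Lambda(a)_L=\sum_H\big(\Lambda(a)_{L\cap H}+a_{\min(L\cap H)}\otimes X_{L\cap H}\big)-a_{\min L}\otimes X_L,$$
where the sum is over the $H$ overlapping $L$, and $X_L$ is the increment over $L$.

**Proposition 6.** *Let $(Y,K)$ and $(Y',K')$ be continuous pairs satisfying the two constraints in (1), with $K,K'$ of bounded variation. Put $Z=Y-Y'$ and $w=Z-(K-K')$. For every grid, every path $X$ and every grid interval $J=[s,t]$,*
$$|Z|_J+[Z]_J\le C(|Z_s|+W_J),\qquad\{Z\}_J\le C\big(\{w\}_J+(|Z_s|+W_J)[X]_J\big). \tag{7}$$

*Proof.* **Step 1: reduction to a linear recursion.** Fix $\eta>0$. Each $x\in D$ is the centre of an open ball of radius at most $\eta$ in which every $y\in D$ has $I(y)\subset I(x)$.

By compactness, for every sufficiently fine refinement $(s_j)$ of the grid in $J$, each $Y([s_{j-1},s_j])$ lies in such a ball. Call its centre $y_j$, and put $y_0=Y_s$. Then $K_{s_{j-1},s_j}\in\Gamma(y_j)$. Choose $y'_j$ likewise, on the same refinement, and set
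$$z_j=y_j-y'_j,\qquad w_j=z_j-(K-K')_{s_j}.$$
These differ from $Z_{s_j}$ and $w_{s_j}$ by at most $2\eta$. By Lemma 5(b),
$$z_j=T_j(z_{j-1}+w_j-w_{j-1}),$$
where each $T_j$ is a convex combination of the $\Pi_I$.

For fixed $z_0$ and $w$, the solution of this recursion is affine in each $T_j$. It is therefore a convex combination of solutions of recursions
$$z_j=\Pi_{I_j}(z_{j-1}+w_j-w_{j-1}) \tag{8}$$
with the same $z_0$ and $w$. The left sides of (7) are seminorms. So it suffices to prove (7) for solutions of (8), and then let $\eta\to0$ with the original grid fixed. Only the oscillations of $w$ are measured on the refinement.

The *type* of a run of consecutive steps of (8) is the union of its sets $I_j$. On a run of type $I$, (5) shows that $\Pi_Iz$ has the same increments as $\Pi_Iw$. It also shows that $z-\Pi_Iz$ solves (8) with input $w-\Pi_Iw$. The bounds (7) and (9) are immediate for $\Pi_Iz$. In proving them for type $I$, we may therefore assume that $z$ and $w$ take values in $F_I$. This also settles the case $I=\emptyset$.

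**Step 2: a uniform bound.** We show by induction on $|I|$ that, on every run of type $I$,
$$\max|z|\le C(|z_{\rm start}|+\operatorname{osc}w). \tag{9}$$
Split the run into successive minimal runs of type $I$, followed possibly by one run of smaller type. Removing the last step from a minimal run gives a smaller type. By induction and boundedness of the projections, (9) holds on each piece.

On a piece of type $I$, write $z$ as the solution with zero input plus the solution starting at zero. Lemma 5(a) gives
$$|z_{\rm end}|_*\le\vartheta|z_{\rm start}|_*+C\operatorname{osc}w. \tag{10}$$
Summing a geometric series proves (9). The same decomposition now gives (10) on every run of type $I$ with values in $F_I$.

**Step 3: proof of (7).** We again induct on the size of the type $I$ of $J$. Split $J$ into successive minimal grid intervals of type $I$, followed possibly by one of smaller type. Call these intervals $B_1,B_2,\dots$, and put $b_i=|z_{\min B_i}|+W_{B_i}$. By (10),
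$$|z_{\min B_{i+1}}|_*\le\vartheta|z_{\min B_i}|_*+CW_{B_i}.$$
Taking $\ell^2$ norms and using superadditivity gives
$$\sum_ib_i^2\le C(|z_s|+W_J)^2. \tag{11}$$

Split each $B_i$ into its last cell and the rest, if there is any. Each such part $H$ satisfies
$$|z|_H+[z]_H\le Cb_i,\qquad\{z\}_H\le C(\{w\}_H+b_i[X]_H).$$
For the last cell this follows from (9), since $\{z\}_H=0$. The other part has smaller type, so the induction hypothesis applies. Now (6), (11) and Cauchy–Schwarz give (7). ∎

## 3. Proof of Theorem 1

### An algebra norm

Let $0<\delta\le1$, and let $J=[s,t]$ be a grid interval with
$$[X]_J\le\delta,\qquad\{X\}_J\le2\delta^2. \tag{12}$$
We omit the subscript $J$ from $[\cdot]$ and $\{\cdot\}$, and put
$$\|a\|=|a|_J+[a]+\delta^{-1}\{a\}.$$

**Lemma 7.** *The following hold with constants independent of $\delta$ and of the grid.*

*(a) If $|a_{u,v}-b_uX_{u,v}|\le\rho(u,v)$ on the grid, with $\rho$ superadditive, then*
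$$\|a-a_s\|\le C\big(\delta(|b|_J+[b])+\rho(s,t)\big).$$

*(b) If $g\in C_b^2$ and $\|a-a_s\|\le L$, then $\|g(a)\|\le C(g,L)$.*

*(c) For a fixed bilinear product, $\|ab\|\le C\|a\|\|b\|$.*

*Proof.* We use the discrete sewing inequality. If $\Xi$ vanishes on cells and $|\partial\Xi_{u,x,v}|\le\omega(u,v)^{3/2}$ with $\omega$ superadditive, then $|\Xi_{u,v}|\le C\omega(u,v)^{3/2}$. Indeed, a partition into $n\ge2$ intervals has a point whose removal changes the sum of $\Xi$ by at most $(2\omega(u,v)/(n-1))^{3/2}$. Remove points successively.

We apply this with $\omega$ a sum of terms $\alpha^{2/3}\gamma^{1/3}$, where $\alpha$ and $\gamma$ are superadditive. Such an $\omega$ is superadditive by Hölder's inequality.

(a) Clearly $|a-a_s|_J\le[a]\le|b|_J[X]+\rho(s,t)$. For $\Xi_{u,v}=\Lambda(a)_{u,v}-b_u\Lambda(X)_{u,v}$,
$$\partial\Xi_{u,x,v}=(a_{u,x}-b_uX_{u,x})\otimes X_{x,v}+b_{u,x}\Lambda(X)_{x,v}.$$
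Sewing gives
$$\{a\}\le|b|_J\{X\}+C\big(\rho(s,t)[X]+[b]\{X\}\big).$$
Now use (12).

(b) For $\Xi_{u,v}=\Lambda(g(a))_{u,v}-Dg(a_u)\Lambda(a)_{u,v}$, Taylor's formula gives
$$|\partial\Xi_{u,x,v}|\le C\big(|a_{u,x}|^2|X_{x,v}|+|a_{u,x}||\Lambda(a)_{x,v}|\big).$$
Hence $\{g(a)\}\le C(\{a\}+[a]^2[X]+[a]\{a\})\le C(g,L)\delta$. The other two terms of the norm are clearly bounded.

(c) Normalise so that $\|a\|=\|b\|=1$. Apply (b) to the pair $(a,b)$ and the product map, cut off outside a large ball. ∎

### The amplification bound

Put $\ell(x)=x^2/\psi(x)$. This function is nonincreasing.

**Proposition 8.** *Let $(Y,K)$ and $(Y',K')$ solve (1) in a model, and put $Z=Y-Y'$. Suppose $V(0,T)<\infty$. There are $C,\kappa,N_0>0$ such that, for all $s<t$ and all integers $N\ge N_0$,*
$$|Z_t|\le C\exp\big(C\,\ell(1/N)\,V(s,t)\big)\,\big(|Z_s|+N^{-\kappa}\big). \tag{13}$$

*Proof.* Constants may depend on the data and on the two solutions, but not on $s,t,N$. Until $\delta$ is fixed, they do not depend on $\delta$.

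Choose $\Omega$ and $\theta$ so that (2) holds for both solutions and $\|\mathbf X\|_{u,v}^p\le\Omega(u,v)$. Choose a grid on $[s,t]$ with at most $N$ cells, each having $\Omega\le\Omega(0,T)/N$. With $\kappa=\theta-1$,
$$\varepsilon:=\sum_{\text{cells }H}\Omega(H)^\theta\le CN^{-\kappa}.$$

Let $\mu(H)$ be the maximum of $\|\mathbf X\|_{u,v}$ over all real $u\le v$ in $H$. Let $q(J)$ be the supremum of $\sum_H\mu(H)^2$ over grid partitions of $J$. A term with $\mu(H)\ge1/N$ is at most $\ell(1/N)\psi(\mu(H))$, and there are at most $N$ other terms. Thus
$$q([s,t])\le\ell(1/N)V(s,t)+1/N. \tag{14}$$

Consider a grid interval $J$ with $q(J)\le\delta^2\le1$ and left endpoint $\tau$. By Chen's relation, $\Lambda(X)_{u,v}$ is $\mathbb X_{u,v}$ minus the sum of $\mathbb X$ over the cells of $[u,v]$. So (12) holds.

*The coefficients.* By (2),
$$|Y_{u,v}-f(Y_u)X_{u,v}|\le Cq([u,v])+|K|_{[u,v]}+\Omega(u,v)^\theta.$$
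The right side is superadditive and bounded on $J$. Hence $[Y]\le C$ and $[f(Y)]\le C$, and Lemma 7(a) gives $\|Y-Y_\tau\|\le C$. The same holds for $Y'$. Write
$$b=f(Y)-f(Y')=g(Y,Y')Z,\qquad g(y,y')=\int_0^1Df(y'+h(y-y'))\,dh.$$
Since $g\in C_b^2$, Lemma 7(b) and (c) give $\|b\|\le C\|Z\|$.

*The input.* Let $w=Z-(K-K')$. For $u$ in a cell $H=[t_k,t_{k+1}]$ of $J$, (2) gives
$$|w_{t_k,u}-b_{t_k}X_{t_k,u}|\le e_H:=C|Z|_J\,\mu(H)^2+2\Omega(H)^\theta.$$
Here $\sum_He_H\le C\delta^2|Z|_J+2\varepsilon$. Summing over cells shows that, for grid points $u<v$,
$$|w_{u,v}-b_uX_{u,v}|\le C\{b\}_{[u,v]}+\sum_{H\subset[u,v]}e_H.$$
Since $\{b\}_J\le\delta\|b\|$, these two bounds and Lemma 7(a) yield
$$\|w-w_\tau\|+o(w)_J\le C(\delta\|Z\|+\varepsilon).$$

*Closing the estimate.* Proposition 6 now gives
$$\|Z\|\le C_1(|Z_\tau|+\delta\|Z\|+\varepsilon),$$
with $C_1\ge1$ independent of $\delta$. Fix $\delta=1/(2C_1)$. Then
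$$|Z|_J\le2C_1(|Z_\tau|+\varepsilon). \tag{15}$$

For $N\ge N_0$, every cell has $q\le\delta^2$. Split $[s,t]$ into successive maximal grid intervals with $q\le\delta^2$. The union of two consecutive ones has $q>\delta^2$. By superadditivity, there are at most $1+2\delta^{-2}q([s,t])$ of them. Iterating (15) and using (14) proves (13). ∎

### Uniqueness in a model

Suppose $Z_0=0$ but $Z\not\equiv0$. For large $n$, let $\tau_n$ be the first time at which $|Z|=e^{-2^n}$. Then $\tau_{n+1}<\tau_n$.

Apply (13) on $[\tau_{n+1},\tau_n]$ with $N=\lceil e^{2^{n+1}/\kappa}\rceil\le e^{c2^n}$, where $c=1+2/\kappa$. This gives
$$e^{2^n}\le2C\exp\big(C\ell(e^{-c2^n})V(\tau_{n+1},\tau_n)\big).$$
For large $n$, therefore,
$$V(\tau_{n+1},\tau_n)\ge\frac{2^{n-1}}{C\,\ell(e^{-c2^n})}.$$
The function $u\mapsto1/\ell(e^{-u})$ is nonincreasing, and its integral over $(0,\infty)$ equals $\int_0^1\psi(x)x^{-3}dx=\infty$. By Cauchy condensation, the right sides have infinite sum. By superadditivity, the left sides sum to at most $V(0,T)$. This is a contradiction.

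So $Y=Y'$. By (2), the increments of $K-K'$ are bounded by $2\Omega^\theta$, and hence $K=K'$.

### Localisation

It suffices to show that two solutions that agree at some time also agree shortly afterwards. For a short time both stay in a small ball contained in one chart $\Phi$. Put
$$\tilde Y=\Phi(Y),\qquad\tilde K=\int D\Phi(Y)\,dK,\qquad\tilde f=(D\Phi\,f)\circ\Phi^{-1},$$
and extend $\tilde f$ to a $C_b^3$ map by a cutoff. Then $(\tilde Y,\tilde K)$ satisfies the constraints of the model.

Enlarge $\Omega$ to dominate $|K|$ and $\|\mathbf X\|^p$. Then $Y_{s,t}=f(Y_s)X_{s,t}+O(\Omega^{2/p})$. Taylor's formula and $\operatorname{Sym}\mathbb X_{s,t}=\frac12X_{s,t}^{\otimes2}$ give
$$\tilde Y_{s,t}=D\Phi(Y_s)Y_{s,t}+\sum_{i,j}D^2\Phi(f_i,f_j)(Y_s)\,\mathbb X^{ij}_{s,t}+O(\Omega^{3/p}).$$
Moreover, $D\Phi(Y_s)K_{s,t}=\tilde K_{s,t}+O(\Omega^{1+1/p})$, and
$$(D\tilde f_j\,\tilde f_i)\circ\Phi=D\Phi\,Df_j\,f_i+D^2\Phi(f_i,f_j).$$
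So (2) holds for $(\tilde Y,\tilde K,\tilde f)$, and uniqueness in the model applies. This proves Theorem 1. ∎

## 4. Proof of Theorem 3

Both examples have the form
$$dY=MY\,d\lambda+d\gamma+dK,\qquad Y_0=0,$$
on $[0,1]$, where $M$ is a matrix, $\lambda$ is scalar and $\gamma$ has bounded variation. The driver is the canonical lift of $(\lambda,\gamma)$. The linear field is cut off outside a ball containing the solutions.

On the $k$-th *cycle* $[1/(k+1),1/k]$, the path $\lambda$ moves monotonically from $0$ to $\pm h_k$ and then monotonically back, where $h_k\downarrow0$. We arrange that $-d\gamma$ lies in $\Gamma(0)$, so that $(0,-\gamma)$ is a solution.

We then construct a nonzero pair $(Y,K)$ that is a classical solution on each cycle, with $Y_t\to0$ as $t\to0$ and $K$ of bounded variation. Such a pair satisfies
$$Y_t=e^{M\lambda_{s,t}}Y_s+\int_s^te^{M\lambda_{u,t}}\,d(\gamma+K)_u$$
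for $s>0$, and by continuity for $s=0$. Expanding the exponentials gives
$$|r_{s,t}|\le C\big(a^3+a(|\gamma|_{[s,t]}+|K|_{[s,t]})\big),\qquad a=\operatorname{osc}(\lambda;[s,t]).$$
Thus (2) holds once $\lambda$ has finite $p$-variation for some $p<3$.

To check the regularity of the driver, let $\chi$ be a gauge or a power $x^p$ with $p>1$. In either case $\chi$ is superadditive. For any partition and any $c>0$,
$$\sum_H\chi(c\operatorname{osc}(\lambda;H))\le4\sum_k\chi(ch_k). \tag{16}$$
Indeed, cycle $k$ consists of two intervals of monotonicity. The partition intervals inside one of them contribute at most $\chi(ch_k)$. At most one other partition interval ends there, and its oscillation is at most $h_k$.

Also $\|\mathbf X\|_{s,t}\le c\max(a,|\gamma|_{[s,t]})$. So $\mathbf X$ has finite $\chi$-variation whenever the right side of (16) is finite.

**(a)** Following [9], take $D=\{y_1\ge0\}\subset\mathbb R^2$, $My=(y_2,y_1)$ and $h_k=2/\sqrt k$. Define $\rho_1=1$ and $\rho_k=\rho_{k+1}\cosh h_k$, so that $\rho_k\asymp k^{-2}$. Cycle $k$ starts at $(0,\rho_{k+1})$ and has three phases.

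1. The path $\lambda$ decreases by $h_k$, while the reflection holds $Y$ fixed.
2. The path $\lambda$ increases by $h_k$, moving $Y$ to $\rho_{k+1}(\sinh h_k,\cosh h_k)$.
3. The path $\gamma$ pushes $Y$ in the direction $(-1,0)$ to $(0,\rho_k)$.

The variations of $\gamma$ and $K$ on this cycle are $O(\rho_kh_k)$, which is summable. By the integral test, $\sum_k\psi(ch_k)<\infty$ exactly when $\int_0^1\psi(x)x^{-3}dx<\infty$.

**(b)** Take $D=\{y_3\ge(y_1^2+y_2^2)^{1/2}\}$, so that $\Gamma(0)=D$. Let $My=(y_3,0,y_1)$, and put
$$e(\phi)=(\cos\phi,\sin\phi,1),\qquad n(\phi)=(-\cos\phi,-\sin\phi,1).$$
The vector $n(\phi)$ is an inward normal along the boundary ray through $e(\phi)$. Also $Me(0)=e(0)$ and $Me(\pi)=-e(\pi)$.

A *half-turn with loss $\epsilon$* is the following motion, parametrised by $u\in[0,1]$, with $\lambda$ constant:
$$Y=\rho\,e(\phi),\qquad\dot\rho=-\epsilon\rho,\qquad\dot\phi=\pi,\qquad\dot K=\alpha\,n(\phi),\qquad\dot\gamma=\dot Y-\dot K,$$
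where $\alpha=\pi^2\rho/(4\epsilon)$. The vector
$$-\dot\gamma=\epsilon\rho\,e(\phi)-\pi\rho\,e'(\phi)+\alpha\,n(\phi)$$
has third coordinate $\epsilon\rho+\alpha$. Its horizontal part has squared length $(\epsilon\rho-\alpha)^2+\pi^2\rho^2=(\epsilon\rho+\alpha)^2$. Hence $-\dot\gamma\in\Gamma(0)$.

Let $h_k=3/k$, $\rho_1=1$ and $\rho_k=\rho_{k+1}\exp(h_k)$, so that $\rho_k\asymp k^{-3}$. Cycle $k$ starts at $\rho_{k+1}e(0)$ and has four phases.

1. Increase $\lambda$ by $h_k$. This multiplies $Y$ by $\exp(h_k)$.
2. Make a half-turn with loss $h_k/2$.
3. Decrease $\lambda$ by $h_k$. This again multiplies $Y$ by $\exp(h_k)$.
4. Make another half-turn with loss $h_k/2$.

The cycle ends at $\rho_ke(0)$. The variations of $\gamma$ and $K$ on it are $O(\rho_k/h_k)=O(k^{-2})$, which is summable. Finally, $\sum_kh_k^p<\infty$ for every $p>1$. ∎

## 5. Proof of Corollary 2

**Lemma 9.** *Let $X$ be a continuous semimartingale. Suppose $Y=Y_0+\int f(Y)\circ dX+K$, with $Y,K$ continuous and adapted and $K$ of bounded variation. Then (2) holds almost surely for the Stratonovich lift.*

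*Proof.* Fix $p\in(2,3)$. The Stratonovich lift of the semimartingale $(f(Y),X)$ has finite $p$-variation [8, Ch. 14]. So there is a random control with
$$\|\mathbf X\|_{s,t}+|Y_{s,t}|\le\Omega(s,t)^{1/p},\qquad|Y_{s,t}-f(Y_s)X_{s,t}|\le\Omega(s,t)^{2/p}.$$
By (4), $|\partial r|\le C\Omega^{3/p}$. The sewing lemma gives $r_{s,t}=G_{s,t}+O(\Omega^{3/p})$ for a continuous path $G$, whose increments are the limits of $\sum r_{u,v}$ along partitions of vanishing mesh.

Along deterministic partitions, $\sum f(Y_u)X_{u,v}$ converges in probability to the Itô integral, and $\sum f^{(2)}(Y_u)\mathbb X_{u,v}$ converges to the Stratonovich correction. Hence $G$ is constant. ∎

**(a)** Suppose that for some $c>0$,
$$\sup_{s<t}\mathbb E\exp\big(c\|\mathbf X\|_{s,t}^2/(t-s)\big)<\infty. \tag{17}$$
The Garsia–Rodemich–Rumsey inequality [8, App. A] then gives $\|\mathbf X\|_{s,s+h}^2\le C(\omega)\,h\log(e+1/h)$ almost surely. So (O) holds with $\psi(x)=x^2/\log(e+1/x)$.

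Markovian rough paths satisfy (17) by [8, Cor. 16.12].

For a semimartingale, stop at $T$ and change time continuously so that the bracket and the finite variation part are $1$-Lipschitz. This does not change the ψ-variation. The Burkholder–Davis–Gundy inequality for continuous martingales has constant $O(\sqrt q)$. On bounded time intervals it gives, for all $q\ge2$,
$$\|X_{s,s+h}\|_{L^q}\le C\sqrt{qh},\qquad\|\mathbb X_{s,s+h}\|_{L^q}\le Cqh.$$
This implies (17). Now apply Theorem 1 and Lemma 9.

**(b)** We use Aida's compactness argument. These domains satisfy conditions (A) and (B) of [13]. For such domains, Aida [2, §§2, 5.1] proves that solutions exist and satisfy
$$|Y_{s,t}|+|K|_{[s,t]}\le C|t-s|^\beta,\qquad|r_{s,t}|\le C|t-s|^{3\beta}+C|t-s|^\beta|K|_{[s,t]},$$
with $C$ uniform over bounded sets of $\beta$-Hölder rough paths. The last term bounds the cross integral of $K$ and $X$ in his expansion.

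Thus every subsequence of $(Y^n,K^n,|K^n|_{[0,\cdot]})$ has a uniformly convergent subsequence. The remainder bound passes to the limit and gives (2). The constraints pass to the limit by continuity of the Skorokhod map [13]. Theorem 1 identifies the limit.

**(c)** By (b), the solution map is continuous on the set of $\beta$-Hölder rough paths satisfying (O). This set has full measure by (a), and it contains the lifts of all $W^{1,2}$ paths. Chevyrev and Ogrodnik [16] proved that the $\beta$-Hölder support of a Markovian rough path is the closure of these lifts. Both inclusions follow. ∎

## 6. Proof of Theorem 4

We use the following results of Cépa [4].

* For each continuous input $v$ starting in $D$, there is a unique pair with $Y=v+K$ satisfying the constraints of (3). The map $v\mapsto Y$ is continuous in the uniform norm.
* Any two such pairs satisfy $\langle Y-Y',dK-dK'\rangle\le0$.
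* There are $a\in\mathbb R^d$, $c_1>0$ and $c_2\ge0$, depending only on $A$, such that
$$c_1|K|_{[s,t]}\le-\int_s^t\langle Y-a,dK\rangle+c_2\int_s^t(|Y-a|+c_1)\,du. \tag{18}$$
* The Itô inclusion with Lipschitz coefficients has a unique strong solution.

The last fact and Lemma 9 show that the Stratonovich solution solves (3). It remains to prove uniqueness.

We also need a form of Tanaka's inequality [15]. Suppose two inputs agree at time $s$ and differ by at most $\rho$ on $[s,t]$. Put $L_u=K_{s,u}-K'_{s,u}$. Then $|L-(Y-Y')|\le\rho$, so monotonicity gives
$$|L_t|^2=2\int_s^t\langle L,dL\rangle\le2\rho\,(|K|_{[s,t]}+|K'|_{[s,t]}),\qquad|Y_t-Y'_t|\le\rho+|L_t|. \tag{19}$$

**Step 1: a stable scheme.** Put $h=T/N$ and $t_k=kh$. For $x\in D$, let $S_k(x)$ be the value at $t_{k+1}$ of the solution with input
$$x+f(x)X_{t_k,t}+f^{(2)}(x)\mathbb X_{t_k,t},\qquad t\in[t_k,t_{k+1}].$$
The $S_k$ are independent random continuous maps. Put $S_{j,l}=S_{l-1}\circ\dots\circ S_j$, with $S_{l,l}$ the identity.

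The difference of the inputs from $x$ and $x'$ is an Itô process whose coefficients are bounded by $H_t=C|x-x'|(1+|X_{t_k,t}|)$. Let $Z$ be the difference of the solutions. For $q\ge2$, Itô's formula, monotonicity and Young's inequality give
$$d|Z|^q\le C_q(|Z|^q+H^q)\,dt+d(\text{local martingale}).$$
Localisation and Gronwall's lemma yield $\mathbb E|S_k(x)-S_k(x')|^q\le e^{C_qh}|x-x'|^q$. By independence,
$$\mathbb E|S_{j,l}(x)-S_{j,l}(x')|^q\le e^{C_qT}|x-x'|^q.$$

Fix $\eta=1/30$. Extend these maps to $\mathbb R^d$ by first projecting onto the convex set $D$. By Kolmogorov's criterion, their $(1-\eta)$-Hölder seminorms on any fixed ball have moments of every order, bounded uniformly in $j,l,N$.

A union bound and Borel–Cantelli give the following statement almost surely. For every ball and all sufficiently large $N$,
$$|S_{j,l}(x)-S_{j,l}(x')|\le N^\eta|x-x'|^{1-\eta}\quad\text{for all }j\le l\text{ and all }x,x'\text{ in the ball}. \tag{20}$$
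Fix a sample for which this holds and $\|\mathbf X\|_{s,t}\le C|t-s|^{2/5}$. The rest of the proof is deterministic.

**Step 2: every solution is close to the scheme.** Let $(Y,K)$ solve (3) on some interval. We consider only cells inside this interval. Enlarge its control $\Omega$ to dominate $|t-s|+|K|_{[s,t]}$. Then
$$|Y_{s,t}-f(Y_s)X_{s,t}|\le C(|t-s|^{4/5}+\Omega(s,t)).$$
By (4), $|\partial r_{s,u,t}|\le C|t-s|^{1/5}\Omega(s,t)$. The right side is a control raised to the power $6/5$. By (2), sums of $r$ along fine partitions tend to zero. The sewing lemma therefore gives
$$|r_{s,t}|\le C|t-s|^{1/5}\Omega(s,t). \tag{21}$$
In particular, $\rho_k=\sup_{t\in[t_k,t_{k+1}]}|r_{t_k,t}|$ satisfies $\sum_k\rho_k\le CN^{-1/5}$.

On cell $k$, let $(\hat Y,\hat K)$ be the pair defining $S_k(Y_{t_k})$. Its input differs from that of $Y$ by at most $\rho_k$. Let $v_k$ and $\hat v_k$ be the variations of $K$ and $\hat K$ on the cell.

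The oscillation of $\hat Y$ on its cell tends to zero as $N\to\infty$, uniformly in $k$. To see this, take any sequence of cells with $N\to\infty$. Shift their inputs to start at time $0$, and hold them constant after time $h$. A subsequence of these inputs converges uniformly to a constant. The corresponding solutions converge uniformly to a continuous path, so their oscillations on $[0,h]$ tend to zero.

For large $N$, the oscillation is thus at most $c_1/2$. Apply (18) to $(\hat Y,\hat K)$, writing $\hat Y-a=(Y_{t_k}-a)+(\hat Y-Y_{t_k})$. Together with (19), this gives
$$\hat v_k\le C(|\hat K_{t_k,t_{k+1}}|+h)\le C\Big(v_k+h+\sqrt{\rho_k(v_k+\hat v_k)}\Big).$$
Hence $\hat v_k\le C(v_k+h+\rho_k)$, and $\sum_k\hat v_k\le C$.

Let $e_k=|Y_{t_{k+1}}-S_k(Y_{t_k})|$. By (19) and Cauchy–Schwarz,
$$\sum_ke_k\le\sum_k\rho_k+C\Big(\sum_k\rho_k\Big)^{1/2}\le CN^{-1/10}.$$
All the points $Y_{t_{k+1}}$ and $S_k(Y_{t_k})$ therefore lie in a fixed ball. Telescoping and using (20),
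$$\begin{aligned}|Y_{t_l}-S_{j,l}(Y_{t_j})|&\le\sum_{k=j}^{l-1}\big|S_{k+1,l}(Y_{t_{k+1}})-S_{k+1,l}(S_k(Y_{t_k}))\big|\\&\le N^\eta\sum_ke_k^{1-\eta}\le CN^{2\eta-(1-\eta)/10}.\end{aligned} \tag{22}$$
The final exponent is negative.

**Step 3: uniqueness.** Let two solutions agree at time $s$, and let $t_j$ be the first grid point at or after $s$. Their inputs on $[s,t_j]$ differ by $r_{s,\cdot}-r'_{s,\cdot}$. By (19) and (21), $|Y_{t_j}-Y'_{t_j}|\le CN^{-1/10}$.

Now (20) and (22) show that $\max_{l\ge j}|Y_{t_l}-Y'_{t_l}|\to0$, the maximum being over grid points where both solutions are defined. By continuity, $Y=Y'$ after time $s$. By (2), the increments of $K$ and $K'$ also agree. ∎
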